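# The Gaussian fourth moment and effective quantum unique ergodicity on compact arithmetic surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be an $L^2$-normalised Hecke–Maass form with spectral parameter $t$ on a compact arithmetic surface defined by an Eichler order over $\mathbb Q$. We prove unconditionally that $\int f^4=3+O((\log t)^{-c})$, as the random wave model predicts. We also prove arithmetic quantum unique ergodicity with the rate $(\log\log t/\log t)^{1/4}$. The proofs use neither subconvexity nor measure rigidity.

## 1. Introduction

Let $D\subset M_2(\mathbb R)$ be an indefinite quaternion division algebra over $\mathbb Q$, and let $\mathcal O\subset D$ be an Eichler order of reduced discriminant $q$. Let $\Gamma\subset G=\mathrm{PSL}_2(\mathbb R)$ be the image of its units of norm one. Give the compact surface $M=\Gamma\backslash\mathbb H$ its hyperbolic probability measure.

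A *Hecke–Maass form* is a real function $f$ on $M$ with $\|f\|_2=1$ and $\Delta f+(\frac14+t^2)f=0$ that is an eigenfunction of the Hecke operators $T_n$, $(n,q)=1$. We assume $t\ge 3$. Implied constants may depend on $\mathcal O$.

**Theorem A.** There is $c>0$ such that, for every Hecke–Maass form $f$ and every $\chi\in C^1(M)$,
$$\int_M\chi f^4=3\int_M\chi+O\big(\|\chi\|_{C^1}(\log t)^{-c}\big).$$

Let $\mu_f$ be the microlocal lift of $f$ to $\Gamma\backslash G$, recalled in §6. For functions $\chi$ on $M$ it is given by $\mu_f(\chi)=\int\chi f^2$.

**Theorem B.** For every Hecke–Maass form $f$ and every $\chi\in C^\infty(\Gamma\backslash G)$,
$$\mu_f(\chi)=\int\chi+O\Big(\|\chi\|_{C^5}\Big(\frac{\log\log t}{\log t}\Big)^{1/4}\Big).$$

In particular $\|f\|_4\ll1$. This proves the Iwaniec–Sarnak conjecture on $L^p$ norms on these surfaces for $p\le4$, with no factor $t^\varepsilon$. Hölder's inequality also gives $\|f\|_1\ge3^{-1/2}-o(1)$.

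### Previous results

On compact arithmetic surfaces, Sogge's bound $\|f\|_4\ll t^{1/8}$ [So] was improved to $t^{3/28+\varepsilon}$ by Marshall [Ma] and to $t^{3/152+\varepsilon}$ by Humphries and Khan [HK2]. To my knowledge the latter was the best known bound. Hou and Huang [HH] survey the problem and treat the $L^6$ norm.

On the modular surface, Ki [Ki] proved $\|f\|_4\ll t^\varepsilon$ using the Fourier expansion at the cusp. Buttcane and Khan [BK] obtained $\|f\|_4^4\to3$ there under the generalised Lindelöf hypothesis. Unconditional asymptotics were known for dihedral forms [HK1] and Eisenstein series [DjK].

Theorem A is the fourth-moment case of the Gaussian moments conjecture (see [Hu]). Wang and Zhang [WZ] recently settled the third moment on closed negatively curved surfaces. The second moment is Lindenstrauss's theorem [Li], whose proof gives no rate. Rates were known to follow from unproved subconvexity bounds [Wa, BHMWW], and are known for holomorphic forms on the modular surface [HS]. I know of no earlier unconditional rate for general Hecke–Maass forms.

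### Restriction norms

The starting point of this paper is the work of Cheng [Ch]. Extending Blomer [Bl], Cheng bounds the $L^2$ norm of a quadratic base change restricted to $\mathbb H$, on average over forms of prime level, and notes that the optimal individual bound would follow from the Lindelöf hypothesis.

For the split algebra $\mathbb Q\times\mathbb Q$, the base change is $f\otimes f$ and its restricted norm is $\|f\|_4^2$. Theorem A evaluates this norm for every individual form, in the eigenvalue aspect. By Parseval's identity,
$$\sum_{g\ne1}|\langle f^2,g\rangle|^2=2+O((\log t)^{-c}),$$
where $g$ runs over an orthonormal Hecke eigenbasis. By the Watson–Ichino formula, this sum is a weighted first moment of $L(\frac12,f\times f\times g)$.

We do not treat the level aspect, quadratic fields, or non-compact surfaces. Compactness matters in Lemma 2 and through the absence of Eisenstein series in §5.

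### Method

Let $\psi$ be the root mean square of a Hecke eigenfunction over tubes of width $\delta$. Minkowski's inequality gives $|\lambda(n)|\psi\le T_n\psi$ pointwise. However large $t$ is, this inequality can be analysed using only automorphic forms of conductor $\delta^{-O(1)}$.

A lattice point count gives a first bound for $\psi$ (§3). That bound implies a nearly optimal $L^4$ estimate for these auxiliary forms (§4). Together with a large sieve, the $L^4$ estimate gives a much stronger bound for $\psi$ (Theorem C, §5). Theorem B then follows from large deviations for the geodesic flow (§6), and Theorem A from the div–curl lemma (§7).

Several ingredients adapt known ideas:

- amplification and its use on tubes [IS, BL];
- separation of rational points on quadrics [KM];
- the link between tubes and $L^4$ norms [BS], and the broad–narrow decomposition [BG];
- the large sieve of [DuK, BTZ];
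- Linnik's use of large deviations (see [EMV]);
- the compensated compactness of Murat and Tartar [Mu].

## 2. Notation and quoted results

Put $\mathcal M=\Gamma\backslash G$, with Haar measure normalised so that $|\mathcal M|=1$. We write $\|\cdot\|_{(s)}$ for the $L^2$ Sobolev norm of order $s$ on $\mathcal M$. The positive constants $C,c$ may change from line to line.

The group $G$ acts on functions by right translation $\rho$. Put
$$X=\tfrac12\begin{pmatrix}1&0\\0&-1\end{pmatrix},\quad Z=\tfrac12\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad \Theta=\tfrac12\begin{pmatrix}0&1\\-1&0\end{pmatrix},$$
$$U^\pm=Z\pm\Theta,\qquad E^\pm=X\pm iZ,\qquad a(r)=e^{rX},\qquad n^\pm(z)=e^{zU^\pm}.$$
Then $[X,Z]=\Theta$, $[X,\Theta]=Z$ and $[\Theta,Z]=X$. The Casimir operator is
$$\Omega=X^2+Z^2-\Theta^2=X^2-X+U^+U^-.$$

For $(n,q)=1$ let
$$T_n\phi(x)=n^{-1/2}\sum_{\gamma}\phi(n^{-1/2}\gamma x),$$
where $\gamma$ runs over the elements of $\mathcal O$ of norm $n$, modulo units of norm one on the left. Let $T_n^*$ be the same sum restricted to primitive $\gamma$. These operators are self-adjoint and commute with $\rho$, and $T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}$.

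A *Hecke eigenfunction* is any $\phi\in C^\infty(\mathcal M)$ with $T_n\phi=\lambda(n)\phi$ for all such $n$. No archimedean condition is imposed.

We use four standard facts.

**(F1) The spectrum.** We have $L^2(\mathcal M)=\mathbb C\oplus\bigoplus\sigma$. Each $\sigma$ is an infinite-dimensional irreducible representation of $G$, on which $\Omega=-\nu_\sigma$ and $T_n=\lambda_\sigma(n)$.

By [JL], $\sigma$ corresponds to a cuspidal representation $\pi_\sigma$ of $\mathrm{PGL}_2$ of conductor dividing $q$. This representation is a twist of Steinberg at the primes ramified in $D$. Hence $\mathrm{Sym}^2\pi_\sigma$ and $\mathrm{Sym}^4\pi_\sigma$ are cuspidal [GJ, Kim, KS]. For $j=1,2$, the map $\sigma\mapsto\mathrm{Sym}^j\pi_\sigma$ has fibres of size $O(1)$, by multiplicity one and [Ra].

For $N\ge2$ there are $\ll N^{C}$ representations with $|\nu_\sigma|\le N$, by Weyl's law. The analytic conductors of the above lifts of these representations are also $\ll N^{C}$.

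**(F2) Rankin–Selberg theory** (see [ST, §2]). Let $\Pi,\Pi'$ be cuspidal representations of $\mathrm{GL}_m$, $m\le5$. Assume they have trivial central character, are unramified outside $q$, and have analytic conductor at most $Q$, where $Q\geq2$. A superscript $q$ removes the Euler factors at primes dividing $q$.

If $\Pi\not\cong\Pi'$, then $L^q(s,\Pi\times\widetilde\Pi')$ is entire, and it is $\ll(Q(1+|s|))^C$ for $\Re s\ge\frac12$.

If $A_p(\Pi)$ is the Satake matrix and $a_\Pi(p^k)=\operatorname{tr}A_p(\Pi)^k$, then for $\epsilon>0$
$$\sum_{(n,q)=1}\frac{|a_\Pi(n)|^2\Lambda(n)}{n^{1+\epsilon}}\ll\frac1\epsilon+\log Q. \tag{2.1}$$
This is [ST, Lemma 2.3].

**(F3) The Kirillov model** [JL, JS]. Each $\sigma$ is unitarily isomorphic to $L^2(d\xi/|\xi|)$ on $\mathbb R^\times$ or on a half-line. Here $n^+(z)$ acts by $e^{iz\xi}$ and $a(r)$ acts by the substitution $\xi\mapsto e^r\xi$. Smooth compactly supported functions are smooth vectors.

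**(F4) Horocycles** [Bu]. There is $c_1\in(0,1)$ such that, for smooth $\chi$ of mean zero, all $x\in\mathcal M$ and all $N\ge1$,
$$\frac1N\int_0^N\chi(xn^\pm(z))\,dz\ll N^{-c_1}\|\chi\|_{(5)}.$$

## 3. Tube averages and Hecke operators

Let $(Y_1,Y_2,Y_3)$ be a permutation of $(X,Z,\Theta)$, and let $0<\delta\le1$. Throughout we write
$$H=1/\delta,\qquad\ell=\log H.$$
Using the operator norm, define the tube
$$B=\{\pm g\in G:\ \|g\|\le2,\ \operatorname{dist}(g,\mathbb RI+\mathbb RY_1)\le\delta\}.$$
The plane $\mathbb RI+\mathbb RY_1$ is an algebra stable under taking adjugates. So $B=B^{-1}$, and $B^3$ lies within $O(\delta)$ of a bounded segment of $\exp(\mathbb RY_1)$. Both $B$ and $B^3$ have measure $\asymp\delta^2$.

Put
$$W_1=Y_1,\quad W_2=\delta Y_2,\quad W_3=\delta Y_3,\qquad h(y)=\exp\Big(\sum y_iW_i\Big).$$
Let $\mathsf R_i$ and $\mathsf L_i$ denote differentiation on $G$ along $h\mapsto he^{rW_i}$ and $h\mapsto e^{rW_i}h$, respectively. The structure constants of the basis $(W_i)$ are bounded uniformly in $\delta$. Hence there is a small absolute constant $c_0$ such that $\mathcal U=\{h(y):|y|\le c_0\}$ has the following properties, uniformly in $\delta$:

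- $\mathcal U^2\subset B$, and Haar measure on $\mathcal U$ is $\asymp\delta^2dy$;
- in the coordinates $y$, the fields $\mathsf R_i,\mathsf L_i$ have coefficients bounded in $C^\infty$, and both equal $\partial_{y_i}$ at $y=0$.

Let $w$ be the probability density on $\mathcal U$ proportional to a fixed even smooth bump function of $y$. Then $w\ll\delta^{-2}$, the operator $\rho(w)$ is self-adjoint, and
$$\|W_{i_1}\cdots W_{i_k}\rho(w)\|_{L^2\to L^2}\ll_k1. \tag{3.1}$$

For a Hecke eigenfunction $\phi$ define
$$\psi_\phi(x)=\Big(\frac1{|B|}\int_B|\phi(xh)|^2dh\Big)^{1/2},\qquad \mathcal E_{Y_1}(\delta)=\sup_{\|\phi\|_2=1}\|\psi_\phi\|_4^4.$$
The supremum is over all normalised Hecke eigenfunctions.

For the rest of this section, fix such a $\phi$ and write $\psi=\psi_\phi$. Fix $V>0$ such that $\{\psi>V\}$ is non-empty, and put
$$S=\{\psi>V\}\cdot B,\qquad u=\rho(w)1_S.$$
Thus $u\ge0$, $\int u=|S|$ and $\|u\|_2^2\le|S|$.

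**Lemma 1.** We have $\delta^2\ll|S|\ll V^{-2}$, and in particular $V\ll H$. Let $A$ be a linear combination of the $T_n^*$ with non-negative coefficients. If its eigenvalue on $\phi$ has absolute value at least $\frac14$, then
$$V^2|S|^2\ll\|Au\|_2^2. \tag{3.2}$$

*Proof.* Define $\widetilde\psi$ like $\psi$, with $B^3$ in place of $B$. Then $\|\widetilde\psi\|_2=1$. If $x\in x_0B^2$, then $xB^3\supset x_0B$. So $\widetilde\psi\gg V$ on $SB$, and $u$ vanishes outside $SB$. Hence
$$V|S|\ll\langle\widetilde\psi,u\rangle\le|S|^{1/2}.$$
Also $|S|\gg\delta^2$, since $S$ contains a set $x_0B$ and $\mathcal M$ is compact.

Since $A$ commutes with right translation, Minkowski's inequality in $L^2(B^3)$ gives $\widetilde\psi\le4A\widetilde\psi$ pointwise. Therefore
$$\langle\widetilde\psi,u\rangle\le4\langle\widetilde\psi,Au\rangle\le4\|Au\|_2.\qquad\square$$

**The amplifier.** For large $P$, divide the primes in $[P,2P]$ into three classes, according as $\lambda(p)\ge\frac12$, $\lambda(p)\le-\frac12$ or $|\lambda(p)|<\frac12$. One class $\mathcal P$ has $\gg P/\log P$ elements. Set $j=1$ in the first two cases and $j=2$ in the third. Since $\lambda(p^2)=\lambda(p)^2-1$, the eigenvalue of
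$$A_P=\frac1{|\mathcal P|}\sum_{p\in\mathcal P}T_{p^j}$$
on $\phi$ has absolute value at least $\frac12$.

**Lemma 2.** For $N\ge1$, with sums restricted to $(n,q)=1$,
$$\sum_{N^2\le n\le16N^2}\langle T_nu,u\rangle\ll|S|^2N(H+N)^2,$$
$$\sum_{N\le n\le4N}\langle T^*_{n^2}u,u\rangle\ll|S|^2(H+N)^2.$$

*Proof.* Unfolding gives
$$\sqrt n\,T_nu(x)\ll\delta^{-2}\int_S\#\{\gamma\in\mathcal O:\det\gamma=n,\ n^{-1/2}x'^{-1}\gamma x\in B\}\,dx',$$
and similarly for $T_n^*$. We bound these counts, summed over $n$, uniformly in $x,x'$. Recall that non-zero elements of $D$ have non-zero determinant.

In the first sum, any two of the matrices $x'^{-1}\gamma x$ differ by a matrix whose determinant is a non-zero integer. So they are $1$-separated. They have norm $O(N)$ and lie within $O(N\delta)$ of a plane. Their number is therefore $O(N^2(1+N\delta)^2)$.

In the second sum, distinct primitive $\gamma,\gamma'$ of norms $n^2,n'^2$ satisfy $\gamma/n\ne\gamma'/n'$. Hence
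$$0\neq\det\Big(\frac\gamma n-\frac{\gamma'}{n'}\Big)=2-\frac{\operatorname{tr}(\gamma\overline{\gamma'})}{nn'}\in\frac1{nn'}\mathbb Z .$$
So the points $x'^{-1}\gamma x/n$ are $1/(4N)$-separated in the three-dimensional manifold $\mathrm{SL}_2(\mathbb R)$. At most $O(N(1+N\delta)^2)$ such points lie in $B$.

In each case we multiply the count by $\delta^{-2}N^{-1}|S|$ and integrate against $u$. $\square$

**Proposition 3.** For $H$ large there is $V_1\asymp H^{1/2}\ell^2$ such that
$$\int_{V_1}^\infty V^3|\{\psi>V\}|\,dV\ll H^{2/3}\ell^4. \tag{3.3}$$
Consequently $\mathcal E_{Y_1}(\delta)\ll\delta^{-1}\log^4(2/\delta)$ for all $\delta\le1$ and each choice of $Y_1$.

*Proof.* We first show that, for $P\ge H^{1/2}$,
$$V^2|S|\ll P^{-1}\log P+|S|P^2\log^4P. \tag{3.4}$$

Suppose $j=1$, and take $A=A_P^2$. The Hecke relations give $|\mathcal P|^4A^2=\sum e_nT_n$. Here $e_1\ll|\mathcal P|^2$, while $e_n\ll|\mathcal P|$ for products of two primes of $\mathcal P$, and $e_n\ll1$ for products of four. No other $n$ occur. Lemma 2 gives
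$$\|Au\|_2^2\ll\frac{|S|}{|\mathcal P|^2}+|S|^2\Big(\frac{P(H+P)^2}{|\mathcal P|^3}+\frac{P^2(H+P^2)^2}{|\mathcal P|^4}\Big).$$

Suppose $j=2$, and take $A=|\mathcal P|^{-1}\sum_{p\in\mathcal P} T^*_{p^2}$. The eigenvalue of $T^*_{p^2}$ on $\phi$ is $\lambda(p)^2-1-1/p\le-\frac34$. We have $T^*_{p^2}T^*_{p'^2}=T^*_{(pp')^2}$ for $p\ne p'$, and
$$(T^*_{p^2})^2=T^*_{p^4}+(1-1/p)T^*_{p^2}+1+1/p.$$
Lemma 2 now gives
$$\|Au\|_2^2\ll\frac{|S|}{|\mathcal P|}+|S|^2\frac{(H+P^2)^2}{|\mathcal P|^2}.$$
In both cases (3.4) follows from (3.2).

Take $P=cV/\ell^2$, with $c$ small enough that the last term of (3.4) is absorbed by the left side. This is allowed when $V\ge V_1:=c^{-1}H^{1/2}\ell^2$, and it gives $|S|\ll V^{-3}\ell^3$. Since $|S|\gg H^{-2}$, it also forces $V\ll H^{2/3}\ell$. This proves (3.3).

Finally, $\|\psi\|_4^4=4\int_0^\infty V^3|\{\psi>V\}|\,dV$, and the range $V\le V_1$ contributes $O(V_1^2)$. For bounded $H$, use $\psi\ll H$. $\square$

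## 4. From tubes to $L^4$ norms

We use two ways of attaching a Hecke eigenfunction $\phi_\omega$ to a smooth function $\omega(\theta)$ of one variable. In both, $\|\phi_\omega\|_2\asymp\|\omega\|_2$.

**The circle model.** Let $f$ be a Hecke–Maass form and put $s=\frac12+it$. The representation generated by $f$ has an orthonormal basis $(f_k)_{k\in\mathbb Z}$ with $f_0=f$ and
$$\Theta f_k=ikf_k,\qquad E^\pm f_k=(s\pm k)f_{k\pm1}. \tag{4.1}$$
For $\omega=\sum\widehat\omega(k)e^{ik\theta}$ put $\phi_\omega=\sum\widehat\omega(k)f_k$. The Lie algebra acts on $\omega$ by
$$X=s\cos\theta+\sin\theta\,\partial_\theta,\qquad Z=s\sin\theta-\cos\theta\,\partial_\theta,\qquad\Theta=\partial_\theta.$$
Here we take $(Y_1,Y_2,Y_3)=(X,Z,\Theta)$.

**The Kirillov model.** Fix $\sigma$ and a real $t\ne0$ in the domain of its Kirillov model. For $\omega\in C_c^\infty(\mathbb R)$, let $\phi_\omega\in\sigma$ correspond to the function $te^\theta\mapsto\omega(\theta)$, extended by zero. The formula for $\Omega$ gives
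$$X=\partial_\theta,\qquad U^+=ite^\theta,\qquad U^-=it^{-1}e^{-\theta}(\nu_\sigma+\partial_\theta^2-\partial_\theta). \tag{4.2}$$
In this section we assume $t^2=|\nu_\sigma|\ge1$. We take
$$Y_{1}=\tfrac12(U^++\operatorname{sgn}(\nu_\sigma)U^-),\qquad Y_{2}=\tfrac12(U^+-\operatorname{sgn}(\nu_\sigma)U^-),\qquad Y_3=X.$$
Thus $\{Y_1,Y_2\}=\{Z,\Theta\}$.

In both models
$$Y_1=it\,\mathrm c(\theta)+D_1,\qquad Y_2=it\,\mathrm s(\theta)+D_2,\qquad Y_3=\partial_\theta, \tag{4.3}$$
where $(\mathrm c,\mathrm s)$ is $(\cos,\sin)$ or $(\cosh,\sinh)$. Suppose $|t|^{-1/2}\le\delta\le1$, and use the variable $v=\theta/\delta\in(-\frac32,\frac32)$. Then $D_1$ and $\delta D_2$ are differential operators in $v$ of order at most $2$. Their coefficients are bounded in $C^\infty$, uniformly in $t$ and $\delta$.

A *$\delta$-bump* is a function $\omega(\theta)=\alpha((\theta-\theta_0)/\delta)$ whose profile $\alpha$ is smooth, is supported in $[-1,1]$, and has $\|\alpha\|_{C^{11}}\le1$.

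**Lemma 4.** Let $J\ge2$ and $|t|^{-1/2}\le\delta\le1$. Let $\omega,\omega'$ be $\delta$-bumps with the same centre $\theta_0$. Assume one of the following:

(a) their profiles $\alpha,\alpha'$ are supported in intervals at distance at least $1/J$;

(b) $\delta\le J|t|^{-1/2}$.

Then $\|\phi_\omega\phi_{\omega'}\|_2^2\ll J^C\delta^2\mathcal E_{Y_1}(\delta)$.

*Proof.* After a right translation along $Y_3$ we may assume $\theta_0=0$. Write $\phi[\alpha]$ for $\phi_{\alpha(\cdot/\delta)}$.

By the Schwartz kernel theorem there is a distribution $\mathcal Q(y)$ in $v\in(-\frac32,\frac32)^4$, depending smoothly on $y$, such that
$$\langle\mathcal Q(y),\alpha_1\otimes\bar\alpha_2\otimes\alpha_3\otimes\bar\alpha_4\rangle=\int_{\mathcal M}\big(\phi[\alpha_1]\overline{\phi[\alpha_2]}\big)(xh(y))\,\big(\phi[\alpha_3]\overline{\phi[\alpha_4]}\big)(x)\,dx.$$
We must bound $\langle\mathcal Q(0),\Xi\rangle$, where $\Xi=\alpha\otimes\bar\alpha\otimes\alpha'\otimes\bar\alpha'$. We will show that derivatives in $y$ can be traded for derivatives in $v$.

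Call a function or differential operator *tame* if each derivative of its coefficients is $O(J^{O(1)})$, uniformly in $t$ and $\delta$. Write $\equiv$ for equality modulo $\mathcal D\mathcal Q$, where $\mathcal D$ is a tame operator of order at most $2$ that differentiates only in $v$. With $\theta_i=\delta v_i$, formula (4.3) gives
$$\mathsf R_1\mathcal Q\equiv it(\mathrm c(\theta_1)-\mathrm c(\theta_2))\mathcal Q,\quad \mathsf R_2\mathcal Q\equiv it\delta(\mathrm s(\theta_1)-\mathrm s(\theta_2))\mathcal Q,\quad\mathsf R_3\mathcal Q\equiv0. \tag{4.4}$$
Since $dx$ is right invariant, the same equations hold with $-\mathsf L_i,\theta_3,\theta_4$ in place of $\mathsf R_i,\theta_1,\theta_2$.

In case (b) we have $|t|\delta^2\le J^2$. So the multipliers in (4.4) are tame, and $\mathsf R_i\mathcal Q\equiv0$ for all $i$.

In case (a), put
$$m_{12}=-\frac{\mathrm c(\theta_1)-\mathrm c(\theta_2)}{\delta(\mathrm s(\theta_1)-\mathrm s(\theta_2))}.$$
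This equals $\delta^{-1}\tan\frac{\theta_1+\theta_2}2$ or $-\delta^{-1}\tanh\frac{\theta_1+\theta_2}2$, so it is bounded in $C^\infty$ as a function of $v$. Define $m_{34}$ in the same way. The terms containing $t$ cancel in the combinations
$$(\mathsf R_1+m_{12}\mathsf R_2)\mathcal Q\equiv0,\qquad(\mathsf L_1+m_{34}\mathsf L_2)\mathcal Q\equiv0,\qquad\mathsf R_3\mathcal Q\equiv0.$$
This is a linear system for $\nabla_y\mathcal Q$. At $y=0$ its determinant is $m_{34}-m_{12}$, which has absolute value $\gg1/J$ near $\operatorname{supp}\Xi$. So the system has a tame inverse there for $|y|\le c/J$.

In both cases we obtain $\partial_{y_i}\mathcal Q\equiv0$ for $|y|\le c/J$ and $v$ near $\operatorname{supp}\Xi$. Iterating gives $\partial_y^\beta\mathcal Q=\mathcal D_\beta\mathcal Q$, where $\mathcal D_\beta=\mathcal D_\beta(y,v,\partial_v)$ is tame of order at most $2|\beta|$. The Sobolev embedding $W^{3,1}\subset L^\infty$ in three variables now yields
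$$|\langle\mathcal Q(0),\Xi\rangle|\ll J^3\sum_{|\beta|\le3}\int_{|y|\le c/J}|\langle\mathcal Q(y),{}^t\mathcal D_\beta\Xi\rangle|\,dy.$$

Each ${}^t\mathcal D_\beta\Xi$ is supported in $[-1,1]^4$ and has $C^5$ norm $O(J^C)$ in $v$. Expand it in a Fourier series on $[-\pi,\pi]^4$. The coefficients are $O(J^C(1+|\mathbf n|)^{-5})$ uniformly in $y$, and this is summable over $\mathbf n\in\mathbb Z^4$.

Insert in each variable a fixed cutoff $\chi_0$, supported in $(-\frac32,\frac32)$ and equal to $1$ on $[-1,1]$. Each term is then a tensor product of functions $\chi_0(v)e^{inv}$, and $\|\phi[\chi_0e^{inv}]\|_2^2\ll\delta$. By the inequality $2|z_1z_2|\le|z_1|^2+|z_2|^2$, it remains to show that any two Hecke eigenfunctions satisfy
$$\int_{|y|\le c_0}\int_{\mathcal M}|\phi(xh(y))|^2|\phi'(x)|^2\,dx\,dy\ll\mathcal E_{Y_1}(\delta)\|\phi\|_2^2\|\phi'\|_2^2.$$
Replace $x$ by $xh'$ and average over $h'\in\mathcal U$. Since $\mathcal U^2\subset B$, the left side is $\ll\int\psi_\phi^2\psi_{\phi'}^2$. The Cauchy–Schwarz inequality finishes the proof. $\square$

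Let $\mathcal N(\delta)$ be the supremum of $\|\phi_\omega\|_4^4$ over all $\delta$-bumps $\omega$.

**Proposition 5.** There is an absolute constant $C_1$ such that, for every integer $J\ge2$ and all $|t|^{-1/2}\le\delta\le1$,
$$\frac{\mathcal N(\delta)}\delta\ll J^C\sum_{\substack{k\ge0\\ \delta_k\ge|t|^{-1/2}}}C_1^k\,\delta_k\,\mathcal E_{Y_1}(\delta_k),\qquad\delta_k=\delta J^{-k}. \tag{4.5}$$
In particular, in both models,
$$\mathcal N(1)\ll\exp\big(C\sqrt{\log|t|}\big). \tag{4.6}$$

*Proof.* Fix a smooth $b$ supported in $[-1,1]$ with $\sum_{i\in\mathbb Z}b(v-i)=1$. Split a $\delta$-bump as $\omega=\sum_{|i|\le J}\omega_i$, by multiplying its profile by $b(Jv-i)$. Each $\omega_i$ is $O(1)$ times a $(\delta/J)$-bump, with an absolute constant. It is also $O(J^{11})$ times a $\delta$-bump with the original centre.

For complex numbers $z_i$, comparison with the largest term gives
$$\Big|\sum_{|i|\le J}z_i\Big|\le5\max_i|z_i|+(2J+1)\max_{|i-i'|\ge3}|z_iz_{i'}|^{1/2}.$$
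Apply this to $z_i=\phi_{\omega_i}(x)$, take fourth powers and integrate. Lemma 4(a) gives
$$\mathcal N(\delta)\le C_1J\,\mathcal N(\delta/J)+O(J^C\delta^2\mathcal E_{Y_1}(\delta)).$$
Iterate until $\delta_k\le J|t|^{-1/2}$, and then use Lemma 4(b). This proves (4.5).

For (4.6), use Proposition 3 and take $J=\lceil2\exp\sqrt{\log|t|}\rceil$. $\square$

## 5. A log-normal tail bound

In this section the tube $B$ has direction $Y_1=X$, and $H$ is large. We keep the notation $\psi,V,S,u$ of §3.

**Theorem C.** For every Hecke eigenfunction $\phi$ with $\|\phi\|_2=1$ and every $V\ge1$,
$$V^2|\{\psi_\phi>V\}|\ll\ell\exp\big(-c(\log V)^2/\ell\big).$$

Let $u_\sigma$ be the projection of $u$ to $\sigma$. The first step is to show that no single representation carries much of $u$.

**Lemma 6.** If $|\nu_\sigma|\le H^4$, then $\|u_\sigma\|_2^2\ll e^{C\sqrt\ell}|S|^{3/2}$.

*Proof.* Let $e\in\sigma$ be a unit vector and put $\varphi=\rho(w)e$, so that $\langle u,e\rangle=\langle1_S,\varphi\rangle$. By (3.1),
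$$\|X^k\varphi\|_2\ll_k1,\qquad\|\varphi\|_{(k)}\ll_kH^k.$$
Let $\mathcal K(\xi)$ be the Kirillov function of $\varphi$. By the first bound, $\mathcal K$ and its derivatives of each order in $\log|\xi|$ are bounded.

The part of $\mathcal K$ with $|\xi|\ge H^2$ has norm at most $H^{-2}\|U^+\varphi\|_2\ll1/H$.

Put $N=H^{6/c_1}$. The multiplier $N^{-1}\int_0^Ne^{iz\xi}dz$ has absolute value at least $\frac12$ for $|\xi|\le1/N$. So (F4) shows that the part with $|\xi|\le1/N$ has norm $\ll N^{-c_1}H^5=1/H$.

A partition of unity in $\log|\xi|$ now writes $\varphi$ as a sum of $O(\ell)$ bounded multiples of vectors $\phi_\omega$, with each $\omega$ a $1$-bump, plus an error of $L^2$ norm $O(1/H)$.

If $|\nu_\sigma|\ge1$, then (4.6) gives $\|\phi_\omega\|_4\ll e^{C\sqrt\ell}$. If $|\nu_\sigma|<1$, take $t=\pm1$ and translate the centre of $\omega$ to $0$. Then (4.2) and Sobolev's inequality give $\|\phi_\omega\|_\infty\ll1$. By Hölder's inequality,
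$$|\langle1_S,\varphi\rangle|\ll\ell e^{C\sqrt\ell}|S|^{3/4}+|S|^{1/2}/H.$$
Since $1/H\ll|S|^{1/2}$, the lemma follows. $\square$

The second step is to show that the amplifier is large on only a few representations. Let $a_\sigma$ be the eigenvalue of $A_P$ on $\sigma$.

**Lemma 7.** Let $P\le H$ be large. There is a positive integer $k\asymp\ell/\log P$ such that
$$\sum_{|\nu_\sigma|\le H^4}|a_\sigma|^{2k}\ll(C\ell)^ke^{C\sqrt\ell}.$$

*Proof.* By (F1), it suffices to sum over the set $\mathcal F$ of distinct representations $\Pi=\mathrm{Sym}^j\pi_\sigma$. The size of $\mathcal F$ and the conductors of its members are $H^{O(1)}$. We have $\lambda_\sigma(p^j)=\operatorname{tr}A_p(\Pi)$.

Take $k=\lceil C_2\ell/\log P\rceil$ with $C_2$ a large constant, and put $N=(2P)^k$. Then $H^{C_2}\le N\le H^{O(1)}$.

Let $\boldsymbol\mu=(\mu_p)_{p\nmid q}$ range over families of partitions, almost all of them empty. With $s_\mu$ the Schur polynomial, put
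$$n(\boldsymbol\mu)=\prod_p p^{|\mu_p|},\qquad s_{\boldsymbol\mu}(\Pi)=\prod_ps_{\mu_p}(A_p(\Pi)).$$
Recall that $(\operatorname{tr}A)^r=\sum_{|\mu|=r}d_\mu s_\mu(A)$, where $\sum_{|\mu|=r} d_\mu^2=r!$. The multinomial theorem therefore gives
$$\Big(\sum_{p\in\mathcal P}\operatorname{tr}A_p(\Pi)\Big)^k=\sum_{n(\boldsymbol\mu)\le N}b_{\boldsymbol\mu}s_{\boldsymbol\mu}(\Pi),\qquad\sum_{\boldsymbol\mu} b_{\boldsymbol\mu}^2=k!\,|\mathcal P|^k,$$
with $b_{\boldsymbol\mu}$ independent of $\Pi$.

Consider the Gram matrix
$$\mathcal G(\Pi,\Pi')=\sum_{\boldsymbol\mu}s_{\boldsymbol\mu}(\Pi)\overline{s_{\boldsymbol\mu}(\Pi')}\,e^{-n(\boldsymbol\mu)/N}.$$
Its norm is at most its largest absolute row sum. By duality,
$$\sum_{\Pi\in\mathcal F}\Big|\sum_{p\in\mathcal P}\operatorname{tr}A_p(\Pi)\Big|^{2k}\ll k!\,|\mathcal P|^k\max_\Pi\sum_{\Pi'}|\mathcal G(\Pi,\Pi')|.$$
Cauchy's identity for Schur polynomials gives
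$$\mathcal G(\Pi,\Pi')=\frac1{2\pi i}\int_{(2)}L^q(s,\Pi\times\widetilde\Pi')\Gamma(s)N^s\,ds.$$

For $\Pi\ne\Pi'$, move the contour to $\Re s=\frac12$. By (F2), these terms contribute $N^{1/2}H^{O(1)}$ to a row sum, with an exponent independent of $C_2$. This is $O(N)$ if $C_2$ is large enough.

For $\Pi=\Pi'$, the Dirichlet coefficients are non-negative. Hence
$$\mathcal G(\Pi,\Pi)\ll N^{1+1/\ell}L^q(1+1/\ell,\Pi\times\widetilde\Pi)\ll N\prod_{i=0}^j|L^q(1+1/\ell,\mathrm{Sym}^{2i}\pi_\sigma)|.$$
The factor with $i=0$ is $O(\ell)$. For $\Pi_i=\mathrm{Sym}^{2i}\pi_\sigma$ with $i=1,2$, Cauchy–Schwarz and (2.1) give
$$|\log L^q(1+1/\ell,\Pi_i)|^2\le\sum_{(n,q)=1}\frac{|a_{\Pi_i}(n)|^2\Lambda(n)}{n^{1+1/\ell}}\ \sum_{n\ge2}\frac{\Lambda(n)}{n\log^2n}\ll\ell.$$

So every row sum is $O(Ne^{C\sqrt\ell})$. Dividing by $|\mathcal P|^{2k}$ gives the bound $(2Pk/|\mathcal P|)^ke^{C\sqrt\ell}$. Finally, $Pk/|\mathcal P|\ll k\log P\ll\ell$. $\square$

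*Proof of Theorem C.* We always have $V^2|\{\psi>V\}|\le1$. So we may assume that $\log V\ge C_3\sqrt\ell$ for a large constant $C_3$, and that $\{\psi>V\}$ is non-empty.

Take $P=V^{1/2}\ll H^{1/2}$ and expand $\|A_Pu\|_2^2$ spectrally. The operator $A_P$ has norm $O(P)$, so the constant functions contribute $O(V|S|^2)$. By (3.1) we have $\|\Omega u\|_2^2\ll H^4|S|$. So the representations with $|\nu_\sigma|>H^4$ contribute $O(H^{-3}|S|)$.

For the remaining $\sigma$, Hölder's inequality and Lemmas 6 and 7 give
$$\begin{aligned}\sum_\sigma|a_\sigma|^2\|u_\sigma\|_2^2&\le|S|^{1-1/k}\Big(\max_\sigma\|u_\sigma\|_2^2\sum_\sigma|a_\sigma|^{2k}\Big)^{1/k}\\&\ll\ell\,|S|\big(e^{C\sqrt\ell}|S|^{1/2}\big)^{1/k}\ll\ell\,|S|\,V^{-1/(2k)}.\end{aligned}$$
The last step uses $|S|\ll V^{-2}$ and the choice of $C_3$. Now (3.2) gives
$$V^2|S|\ll V|S|+H^{-3}+\ell V^{-1/(2k)}.$$
The first term is absorbed by the left side. The second is dominated by the third, since $V\ll H$. As $k\asymp\ell/\log V$, the theorem follows. $\square$

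**Corollary 8.** There is $\eta\in(0,1)$ such that $\mathcal E_X(\delta)\ll\delta^{-1+\eta}$ for all $\delta\le1$. In the circle model of any Hecke–Maass form,
$$\mathcal N(\delta)\ll\delta^{1+\eta}\quad(t^{-1/2}\le\delta\le1),\qquad\|f_k\|_4\ll(1+|k|)^{11}. \tag{5.1}$$

*Proof.* Split $\int V^3|\{\psi>V\}|\,dV$ at $H^{1/4}$ and $V_1$. The first range gives $O(H^{1/2})$. The second gives $O(H^{1-c}\ell^5)$, by Theorem C. The third is bounded by (3.3). This proves the first claim.

Next apply (4.5) with a fixed $J$ such that $J^\eta\ge2C_1$. The series converges geometrically, which gives the bound for $\mathcal N(\delta)$. Finally, $e^{ik\theta}$ is a combination of $O(1)$ bumps of width $1$, with coefficients $O((1+|k|)^{11})$. $\square$

## 6. Proof of Theorem B

Put $\chi^\tau(x)=\tau^{-1}\int_0^\tau\chi(xa(r))\,dr$.

**Proposition 9.** Let $\chi$ be real and smooth, with mean zero and $\|\chi\|_{C^5}\le1$. Let $\tau=n\log2$ with $n$ a large integer. Then every Hecke eigenfunction with $\|\phi\|_2=1$ satisfies
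$$\int\chi^\tau|\phi|^2\ll\Big(\frac{\log\tau}{\tau}\Big)^{1/4}.$$

*Proof.* We first prove the large deviation bound
$$|\{|\chi^\tau|>\epsilon\}|\ll e^{-c\epsilon^2\tau}\qquad(0<\epsilon\le1). \tag{6.1}$$
Fix $x$, and choose $z\in[0,1]$ uniformly at random. Let $\mathbb E_i$ be conditional expectation on the dyadic intervals of length $2^{-i}$. We have
$$n\chi^\tau(xn^-(z))=\sum_{0\le k<n}F_k(z),\qquad F_k(z)=\chi^{\log2}\big(xa(k\log2)n^-(2^kz)\big).$$

For $i\le k$, (F4) gives $\mathbb E_iF_k\ll2^{-c_1(k-i)}$. For $i\ge k$, the bound $F_k'\ll2^k$ gives $F_k-\mathbb E_iF_k\ll2^{k-i}$. Hence $F=\sum F_k$ satisfies
$$\mathbb E_0F\ll1,\qquad F-\mathbb E_nF\ll1,\qquad\mathbb E_iF-\mathbb E_{i-1}F\ll1.$$
Azuma's inequality gives $\mathbb P(|F|>\epsilon n)\ll e^{-c\epsilon^2n}$. Integrating over $x$ proves (6.1).

Now take $\delta=e^{-\tau}$, so that $\ell=\tau$. For $h\in B$ and $0\le r\le\tau$ we have
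$$ha(r)=a(r+r_0)(I+O(\delta e^r)),$$
where $r_0=O(1)$ depends only on $h$. Therefore $\chi^\tau(xh)=\chi^\tau(x)+O(1/\tau)$, and so
$$\int\chi^\tau|\phi|^2=\int\chi^\tau\psi_\phi^2+O(1/\tau).$$

Put $V_0=\exp(C\sqrt{\tau\log\tau})$ with $C$ large. Summing Theorem C over dyadic $V$ gives $\int_{\psi_\phi>V_0}\psi_\phi^2\ll1/\tau$. Together with (6.1), this yields
$$\int|\chi^\tau|\psi_\phi^2\ll\epsilon+V_0^2e^{-c\epsilon^2\tau}+1/\tau.$$
Choose $\epsilon$ to be a large multiple of $(\log\tau/\tau)^{1/4}$. $\square$

It remains to compare $\mu_f$ with a measure $|\phi|^2dx$. This step is standard [Ze, Wo], and we include it to make the errors explicit.

Write $\chi=\sum\chi_m$ with $\Theta\chi_m=im\chi_m$. Then $\|\chi_m\|_{C^1}\ll_k(1+|m|)^{-k}\|\chi\|_{C^{k+1}}$. Define
$$I_\chi(a,b)=\int\chi f_a\bar f_b=\int\chi_{b-a}f_a\bar f_b,\qquad\mu_f(\chi)=\sum_{m\in\mathbb Z}I_\chi(0,m).$$
From (4.1) and $\bar s=1-s$ we get
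$$E^+(f_a\bar f_{b+1})=(s+a)f_{a+1}\bar f_{b+1}-(s+b)f_a\bar f_b, \tag{6.2}$$
$$E^+(f_a\bar f_{b+1})+E^-(f_{a+1}\bar f_b)=(a+b+1)(f_{a+1}\bar f_{b+1}-f_a\bar f_b). \tag{6.3}$$
Integrating (6.2) against $\chi_{b-a}$ gives
$$I_\chi(a+1,b+1)-I_\chi(a,b)\ll t^{-1}(1+|a|+|b|)\|\chi_{b-a}\|_{C^1}. \tag{6.4}$$

Let $K=\lfloor t^{1/3}\rfloor$ and $\phi=K^{-1/2}\sum_{0\le a<K}f_a$. This is a Hecke eigenfunction of norm one. By (6.4),
$$\begin{aligned}\int\chi|\phi|^2&=\sum_{|m|<K}\Big(1-\frac{|m|}K\Big)I_\chi(0,m)+O\Big(\frac{K^2}t\|\chi\|_{C^5}\Big)\\&=\mu_f(\chi)+O(t^{-1/3}\|\chi\|_{C^5}).\end{aligned} \tag{6.5}$$

Next write $2X=E^++E^-$. Applying (6.4) to $E^-\chi$, and then (6.3), we find
$$\begin{aligned}2\mu_f(X\chi)&=\sum_b\big(I_{E^+\chi}(0,b+1)+I_{E^-\chi}(1,b)\big)+O(t^{-1}\|\chi\|_{C^5})\\&=-\sum_b(b+1)\big(I_\chi(1,b+1)-I_\chi(0,b)\big)+O(t^{-1}\|\chi\|_{C^5}).\end{aligned}$$
One more application of (6.4) gives
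$$\mu_f(X\chi)\ll t^{-1}\|\chi\|_{C^5}. \tag{6.6}$$

To prove Theorem B we may assume that $t$ is large. Since $\mu_f(1)=1$, we may also assume that $\chi$ is as in Proposition 9. Choose $\tau=\frac1{30}\log t+O(1)$. For $0\le r\le\tau$ we have $\|\rho(a(r))\chi\|_{C^5}\ll e^{5r}\ll t^{1/6}$. So (6.6) and (6.5) give
$$\mu_f(\chi)=\int\chi^\tau|\phi|^2+O(t^{-1/6}).$$
Proposition 9 completes the proof. $\square$

## 7. Proof of Theorem A

We may assume that $t$ is large, since (5.1) covers bounded $t$. Put $\varepsilon=(\log t)^{-1/70}$. In Steps 1–3, the symbols $\lesssim$ and $O^*$ allow a constant factor times a fixed power of $1+|a|+|b|+|m|+|n|$, where $a,b,m,n$ are the indices involved.

**Step 1: products of two factors.** Put
$$g_{a,b}=\begin{cases}(-1)^a&\text{if }a+b=0,\\0&\text{otherwise.}\end{cases}$$
Then $g_{a,b}=g_{b,a}$ and $g_{a+1,b}=-g_{a,b+1}$.

Apply Theorem B to the weight components of a test function. Since $f_0$ is real and $\|\cdot\|_{C^5}\ll\|\cdot\|_{(7)}$, this gives
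$$\|f_0f_b-g_{0,b}\|_{(-7)}\ll(\log t)^{-1/5}.$$
The identity $E^+(f_af_b)=(s+a)f_{a+1}f_b+(s+b)f_af_{b+1}$ gives
$$\|f_{a+1}f_b+f_af_{b+1}\|_{(-7)}\lesssim1/t.$$
Hence $\|f_af_b-g_{a,b}\|_{(-7)}\lesssim(\log t)^{-1/5}$ for all $a,b$. By (5.1) we also have $\|f_af_b\|_2\lesssim1$. Interpolation yields
$$\|f_af_b-g_{a,b}\|_{(-1)}\lesssim\varepsilon^2. \tag{7.1}$$

**Step 2: the div–curl argument.** From (4.1) we obtain a conservation law in which $t$ does not appear:
$$E^+(f_af_b)-E^-(f_{a+1}f_{b+1})=(a+b+1)(f_{a+1}f_b+f_af_{b+1}). \tag{7.2}$$
Define a complex vector field $\mathbf V$ and a one-form $\alpha$ on $\mathcal M$ by
$$\mathbf V=f_af_b\,E^+-f_{a+1}f_{b+1}\,E^-,$$
$$\alpha(E^+)=f_{m+1}f_{n+1}-g_{m+1,n+1},\qquad\alpha(E^-)=f_mf_n-g_{m,n},\qquad\alpha(\Theta)=0.$$

Since $[E^+,E^-]=-2i\Theta$, both $\operatorname{div}\mathbf V$ and $d\alpha(E^+,E^-)$ have the form (7.2). The components $d\alpha(\Theta,E^\pm)$ involve only derivatives along $\Theta$. So (5.1) and (7.1) give
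$$\|\mathbf V\|_2+\|\operatorname{div}\mathbf V\|_2+\|\alpha\|_2+\|d\alpha\|_2\lesssim1,\qquad\|\alpha\|_{(-1)}\lesssim\varepsilon^2.$$

Use the Hodge decomposition $\alpha=dF+\beta$, with $\int F=0$ and $d^*\beta=0$. Elliptic estimates give
$$\|F\|_2+\|\beta\|_{(-1)}\lesssim\varepsilon^2,\qquad\|\beta\|_{(1)}\lesssim1.$$
By interpolation, $\|\beta\|_2\lesssim\varepsilon$.

Now let $\chi\in C^1(M)$ with $\|\chi\|_{C^1}\le1$. Then
$$\int\chi\,\alpha(\mathbf V)=-\int F\operatorname{div}(\chi\mathbf V)+\int\chi\,\beta(\mathbf V)=O^*(\varepsilon).$$
Expanding $\alpha(\mathbf V)$ and using (7.1) once more, we obtain
$$\begin{aligned}&\int\chi\,(f_af_bf_{m+1}f_{n+1}-f_{a+1}f_{b+1}f_mf_n)\\&\qquad=(g_{a,b}\,g_{m+1,n+1}-g_{a+1,b+1}\,g_{m,n})\int\chi+O^*(\varepsilon).\end{aligned} \tag{7.3}$$

**Step 3: the fourth cumulant is nearly constant.** Define the symmetric function
$$\kappa(a,b,m,n)=\int\chi f_af_bf_mf_n-(g_{a,b}g_{m,n}+g_{a,m}g_{b,n}+g_{a,n}g_{b,m})\int\chi.$$
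We must bound $\kappa_0=\kappa(0,0,0,0)=\int\chi f^4-3\int\chi$.

By (7.3) and the relation $g_{a+1,m}=-g_{a,m+1}$,
$$\kappa(a,b,m+1,n+1)=\kappa(a+1,b+1,m,n)+O^*(\varepsilon).$$
So $\kappa$ is nearly invariant under translation by $(1,1,-1,-1)$ and, by symmetry, under translation by its permutations. Observe that
$$(1,-1,1,-1)+(1,-1,-1,1)=(2,-2,0,0).$$
These translations therefore reach every vector with even entries and sum zero, in a number of steps linear in its size. Hence
$$\kappa(a,b,m,n)=\kappa_0+O^*(\varepsilon)\quad\text{for even }a,b,m,n\text{ with }a+b+m+n=0. \tag{7.4}$$
If $a+b+m+n\ne0$, then $\kappa(a,b,m,n)=0$, because $\Theta\chi=0$.

**Step 4: the cumulant is small.** Let $t^{-1/2}\le\delta\le1$. Let $\omega_0$ be a $\delta$-bump with a fixed non-negative, non-zero profile, and put
$$\omega(\theta)=\omega_0(\theta)+\omega_0(\theta+\pi).$$
Only even Fourier coefficients occur in $\omega$, and $\widehat\omega(k)\ll_N\delta(1+\delta|k|)^{-N}$ for every $N$.

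By (5.1), the series $\phi_\omega=\sum\widehat\omega(k)f_k$ converges absolutely in $L^4$. Expanding its fourth power and applying (7.4) gives
$$\int\chi\,\phi_\omega^4=\kappa_0\int_0^{2\pi}\omega^4\frac{d\theta}{2\pi}+3\Big(\int_0^{2\pi}\omega^2\frac{d\theta}{2\pi}\Big)^2\int\chi+O(\varepsilon\delta^{-C}).$$
By (5.1), the left side is $O(\delta^{1+\eta})$. The second term on the right is $O(\delta^2)$, while $\int\omega^4\asymp\delta$. Therefore
$$\kappa_0\ll\delta^\eta+\varepsilon\delta^{-C-1}.$$
Taking $\delta=\varepsilon^{1/(C+2)}$ gives $\kappa_0\ll(\log t)^{-c}$. This proves Theorem A. $\square$
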